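\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bw}{\bar\omega}
\newcommand{\bD}{\bar D}
\newcommand{\ein}{e^{\mathrm{in}}}
\newcommand{\eout}{e^{\mathrm{out}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\title{Spontaneous stochasticity of Navier--Stokes flows\\ originating from a steady vortex}
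\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the planar Navier--Stokes equation exhibits spontaneous stochasticity. We construct a compactly supported steady vortex, with vorticity in every $L^p$, $p<\infty$, and perturb it by a noise of amplitude $\eps$, either in the initial datum or as a stochastic force. As $\eps\to0$, with any viscosity $0<\nu\le\eps$, the flow remains random: every limit law is a measure without atoms on solutions of the unforced Euler equation with that same initial datum. The noise is not adapted to the vortex. It only has to strain the fluid at one point. Randomness travels from small to large scales in finite time, as predicted by Lorenz, and to leading order its arrival times depend neither on the noise nor on the viscosity.
\end{abstract}

\section{Introduction and main result}

We consider the Navier--Stokes equation on $\R^2=\C$, in vorticity form, perturbed by a noise $\Xi$ of amplitude $\eps$:
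\begin{equation}\label{eq:NS}
\omega(t)=\omega^\circ+\eps\,\Xi(t)+\int_0^t(\nu\Delta\omega-u\cdot\nabla\omega)\dif t',
\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
For a function $\xi$ we write
$$
|\xi|_*=\|\xi\|_{W^{2,1}}+\|\xi\|_{W^{2,\infty}},
\qquad
Z(\xi)=\mathrm{p.v.}\int_{\C}\frac{\xi(y)}{\bar y^{\,2}}\dif y .
$$
Up to a constant factor, the complex number $Z(\xi)$ is the rate of strain of $K*\xi$ at the origin. We allow two kinds of noise.
\begin{enumerate}
\item[(N1)] \emph{Random initial error.} $\Xi(t)=\xi$ is a random Schwartz function, and $Z(\xi)$ has a probability density on $\C$.
\item[(N2)] \emph{Stochastic force.} $\Xi(t)=\sum_j\beta_j(t)\xi_j$, where the $\beta_j$ are independent Brownian motions, the $\xi_j$ are Schwartz functions with $\sum_j|\xi_j|_*<\infty$, and $Z(\xi_j)\neq0$ for some $j$.
\end{enumerate}
The noise is called \emph{isotropic} if its law is invariant under rotations of the plane.

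For fixed $\nu>0$ the problem \eqref{eq:NS} is well posed, so the randomness disappears as $\eps\to0$. One speaks of \emph{spontaneous stochasticity} when it survives the joint limit $\nu,\eps\to0$. Gancedo, Hidalgo-Torn\'e and Mengual \cite[Section 2]{GHM} propose this as the physical origin of the non-unique Euler flows that they construct from a vortex filament. In their picture, a symmetric singular vortex has a laminar viscous evolution, but vanishing random perturbations break the symmetry and leave a nonzero Reynolds stress in the inviscid limit. As far as we know, such a scenario has not been established for the Navier--Stokes equation with any initial datum. Our main result establishes it for a steady vortex. Let $\mathcal X=C([0,1];C_0(\R^2;\R^2))$, with the uniform norm.

\begin{thm}\label{thm:main}
There is a radial vorticity $\omega^\circ$, with zero mean, supported in $\{|x|<1/10\}$, smooth outside the origin and satisfying
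\begin{equation}\label{eq:logbound}
|\omega^\circ(x)|\lesssim \log\tfrac1{|x|}\,\big(\log\log\tfrac1{|x|}\big)^3,
\end{equation}
with the following property. Let $\Xi$ be any noise of type \emph{(N1)} or \emph{(N2)}, let $0<\nu_j\le\eps_j\to0$, and let $u_j$ be the corresponding velocities in \eqref{eq:NS}. Then the laws of $u_j$ are tight in $\mathcal X$, and every limit law $\mathbf P$ satisfies:
\begin{enumerate}[(i)]
\item $\mathbf P$-almost every $u$ is a weak solution of the unforced Euler equation with $u(0)=K*\omega^\circ$ and $\sup_t\|\operatorname{curl}u(t)\|_{L^p}\le\|\omega^\circ\|_{L^p}$ for all $1<p<\infty$.
\item For every $t>0$, the law of $u|_{[0,t]}$ under $\mathbf P$ has no atoms.
\item There are times $T_n\to0$, continuous linear functionals $Q_n(u)\in\C$ of $u(T_n)$, $n\ge n_0$, and a constant $C$, all independent of $\Xi$ and of $(\nu_j,\eps_j)$, such that
$$
\big||Q_n(u)|-1\big|\le C/n\qquad\mathbf P\text{-almost surely}.
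$$
If the noise is isotropic, then $\mathbf P$ is invariant under rotations, and $Q_n$ can be coupled with a uniform point of the unit circle so that their distance is at most $C/n$.
\end{enumerate}
\end{thm}

The velocity $K*\omega^\circ$ is a compactly supported steady Euler flow, of class $C^\alpha$ for every $\alpha<1$. Without noise, the solution of \eqref{eq:NS} is $e^{\nu t\Delta}\omega^\circ$, and it converges to this steady flow. By (ii), the same flow has probability zero after any vanishing noise with $\eps\ge\nu$, and so does every other single solution. In particular, the scaling $\eps=\sqrt\nu$ is covered.

The functional $Q_n$ is a normalized quadrupole moment of the vorticity at a scale $r_n\to0$, and it vanishes on radial flows. Thus (iii) says that the symmetry breaks at scale $r_n$ at a deterministic time and with a deterministic intensity, up to errors that vanish as $n\to\infty$, while the orientation is random.

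The singularity \eqref{eq:logbound} is very mild. Some singularity is needed: for bounded vorticity, Yudovich's theorem \cite{Yudovich} forces the limit to be deterministic.

\subsection{Open questions and future work}

Theorem \ref{thm:main} holds along every sequence $0<\nu_j\le\eps_j\to0$, but we do not prove that the limit law is unique. We only show that all limit laws share the features in (iii). Some lower bound on $\eps$ in terms of $\nu$ is necessary, but we have no reason to think that $\eps\ge\nu$ is the optimal one.

Our flows are planar. Regarded as flows on $\R^2\times\mathbb T$, they originate from a straight vortex column which is singular on its axis, and the noise does not depend on the axial variable. The circular filament of \cite{GHM}, the flat vortex sheet, and three-dimensional noise are not covered. The flows considered here are also too regular to dissipate energy anomalously.

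\subsection{Overview of literature}

\subsubsection*{Spontaneous stochasticity}
Lorenz \cite{Lorenz} argued that a flow with many scales of motion may have a finite predictability horizon, however small the initial error is. The distinction between this effect and ordinary chaos is discussed in \cite{PDS}. The Lagrangian version of the phenomenon goes back to \cite{BGK}. For the velocity field itself there is strong numerical evidence, for the Kelvin--Helmholtz instability \cite{TBM} and for shell models with thermal noise \cite{BMEG}. Rigorous results are available for non-Lipschitz ordinary differential equations \cite{BB} and for discrete multiscale models \cite{MR}.

\subsubsection*{Instability and nonuniqueness}
Convex integration produces many Euler flows from vortex sheets \cite{Szekelyhidi}, from vortex filaments \cite{GHM}, and with vorticity in $L^p$ for $p$ close to $1$ \cite{BCK}. It does not say whether they arise as inviscid limits. Further recent results for integrable vorticity are reviewed in \cite{Li}. On the other hand, the planar Euler equation is well posed for generic data in $L^2$ \cite{Galeati}.

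Vishik \cite{Vishik} obtained nonuniqueness with $L^p$ vorticity from an unstable radial vortex sustained by an external force; see also \cite{CFMS,ABC}. Albritton, Colombo and Mescolini \cite{ACM} reach these solutions in the vanishing viscosity limit, still with the force, by means of suitably chosen perturbations of the datum. In Theorem \ref{thm:main} no force remains in the limit, and the perturbation is not ours to choose.

Our building block is a smoothed version of the shielded vortex of Flierl \cite{Flierl}. Smoothing a piecewise constant unstable vortex is also the approach of \cite{CFMS}. The unstable orbit is constructed by Grenier's method \cite{Grenier}, and the use of a weak and a strong norm in Lemma \ref{lem:linear} follows the idea of \cite{BGS}. Sequences of widely separated scales, each triggering the next, appear in \cite{CMZ} for a direct cascade and in \cite{CP} for an inverse one.

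\subsubsection{General notation}
\begin{itemize}
\item We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, with $C$ independent of $n$, $\nu$, $\eps$ and the noise. The value of $C$ may change from line to line.
\item We set $\langle f,g\rangle=\int fg$ and $\|f\|=\|f\|_{L^1}+\|f\|_{L^4}$. Recall that $\|K*f\|_{C^{1/2}}\lesssim\|f\|$.
\item Outside the support of $f$, the conjugate of the velocity $K*f$ is the holomorphic function $\frac1{2\pi i}\int\frac{f(y)}{x-y}\dif y$.
\end{itemize}

\subsection{Organization of the paper}
Sections \ref{sec:heur} and \ref{sec:sketch} contain heuristics and an outline of the proof. Section \ref{sec:vortex} is devoted to a single unstable vortex, and Section \ref{sec:nested} defines the datum. In Section \ref{sec:step} we show how one scale triggers the next, and in Section \ref{sec:law} we pass to the limit. The spectrum and the unstable orbit of the building block are studied in the two appendices.

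\section{Heuristics}\label{sec:heur}

\subsection{The predictability horizon}
Consider concentric vortices with radii $r_n\to0$ and vorticities $A_n\to\infty$, each of them unstable at a rate $\mu A_n$. When the vortex $n+1$ breaks, its quadrupole field perturbs the vortex $n$ by a relative amount $(r_{n+1}/r_n)^4$. The latter then needs a time of about $4\log(r_n/r_{n+1})/(\mu A_n)$ to break. If
\begin{equation}\label{eq:Lorenz}
\sum_n\frac{\log(r_n/r_{n+1})}{A_n}<\infty,
\end{equation}
then an error introduced at an arbitrarily small scale reaches the largest one in bounded time. This is Lorenz's argument. The series diverges if $A_n$ is bounded, in agreement with Yudovich's theorem.

\subsection{The Reynolds stress}
In \cite{GHM}, a subsolution of the Euler equation is interpreted as the average of a family of randomly perturbed viscous flows. For our datum this interpretation is rigorous.

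\begin{cor}\label{cor:reynolds}
Let $\mathbf P$ be a limit law in Theorem \ref{thm:main}, let $\bar v=\E u$, and let $R=\E[(u-\bar v)\otimes(u-\bar v)]$. Then
$$
\partial_t\bar v+\operatorname{div}(\bar v\otimes\bar v+R)+\nabla\bar p=0,\qquad \operatorname{div}\bar v=0,\qquad \bar v(0)=K*\omega^\circ,
$$
with $R\ge0$, $R(0)=0$, and $R(T_n)\not\equiv0$ for all large $n$.
\end{cor}

\section{Sketch of the proof}\label{sec:sketch}

We take $\omega^\circ=\sum_nA_n\bw(x/r_n)$, where $\bw$ is a radial vortex with zero circulation whose dominant instability is elliptical, with eigenvalue $\lambda$. We show that the unstable mode of the vortex $n$ evolves like $B_ne^{\lambda A_nt}$, with
$$
B_n\approx D_n+I_n .
$$
Here $D_n$ is the seed produced directly by the noise, and $I_n$ is the seed induced by the inner vortices. Three difficulties arise.

Firstly, the vortex $n+1$ is much faster than the vortex $n$. Hence $I_n$ is determined by the fully nonlinear phase of the former, about which we know almost nothing, and it could vanish. We prove that the vortex $n+1$ follows a fixed Euler solution $W$. Then $I_n$ is proportional to $F(\lambda A_n/A_{n+1})$, where $F$ is the Laplace transform of the quadrupole moment of $W$. This function is holomorphic and has a pole at $\lambda$. Its zeros are therefore isolated, and we choose the $A_n$ so as to avoid them.

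Secondly, the innermost vortices, where viscosity matters, are not under control, and neither are the remains of vortices that broke long ago. We use only the maximum principle for them. They stay in a small disc, and their far field is too weak to matter. In particular, the cascade starts at a level $N=N(\eps)$ where $B_N\approx D_N$.

Thirdly, $D_n$ and $I_n$ might cancel. This can only happen for $n=N-1$, and it is unlikely because the two seeds have different homogeneity in the noise. For $n\le N-2$ the induced seed dominates. The cascade then forgets the size of the noise and remembers only an angle.

\section{The unstable vortex}\label{sec:vortex}

Given a radial vorticity $\bw$ with velocity $\bar u=K*\bw$, we consider the linearized Euler operator
$$
Lf=-\bar u\cdot\nabla f-(K*f)\cdot\nabla\bw
$$
on $L^1\cap L^4$, and its transpose $L^*$.

\begin{prop}\label{prop:vortex}
There exist $0<a<1/10$, a radial $\bw\in C_c^\infty(\R^2)$ with zero mean and support in $\{a\le|x|\le2\}$, and $\lambda\in\C\setminus\R$ with $\mu=\Re\lambda>0$, with the following properties.
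\begin{enumerate}[(i)]
\item There are smooth functions $\phi=\phi_0(|x|)e^{-2i\theta}$ and $\phi^*=\phi_0^*(|x|)e^{2i\theta}$ with $L\phi=\lambda\phi$, $L^*\phi^*=\lambda\phi^*$ and $\langle\phi,\phi^*\rangle=1$. The function $\phi$ is supported in $\operatorname{supp}\bw$, and $\phi^*$ is bounded together with all its derivatives.
\item If $\Pi f=2\Re(\langle f,\phi^*\rangle\phi)$ for real $f$, then $\|e^{sL}(\mathrm{Id}-\Pi)f\|\lesssim e^{\mu s/4}\|f\|$ for $s\ge0$.
\item We have $\int x^2\phi\neq0$, and there are $\gamma_1,\gamma_2\neq0$ such that
$$
-\langle e\cdot\nabla\bw,\phi^*\rangle=
\begin{cases}
\gamma_1Z(\xi)&\text{if }e(x)=\nabla(K*\xi)(0)\,x,\\
\gamma_2m&\text{if }\overline{e(x)}=m/(2\pi ix^3),\ m\in\C.
\end{cases}
$$
\end{enumerate}
\end{prop}
\begin{proof} See Appendix \ref{app:spectrum}. \end{proof}

We fix this vortex and the annulus $\cA=\{a/2\le|x|\le3\}$. We call $\{|x|\le a/4\}$ the \emph{hole}. Notice that $\bar u$ vanishes for $|x|\le a$ and for $|x|\ge2$.

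\begin{lemma}\label{lem:smooth}
Let $k\ge1$, let $f\in H^k$ be supported in $\operatorname{supp}\bw$, and let $\chi\in C_c^\infty$. Then, for $s\ge0$,
$$
\|e^{sL}f\|_{H^k}\le C_ke^{\mu s}\|f\|_{H^k},
\qquad
\|e^{sL^*}(\mathrm{Id}-\Pi^*)\chi\|_{C^2}\le C_\chi e^{\mu s/4}.
$$
\end{lemma}
\begin{proof}
The flow of $\bar u$ rotates each circle, so its derivatives grow polynomially in $s$. The remaining parts of $L$ and $L^*$ are $f\mapsto-(K*f)\cdot\nabla\bw$ and $\chi\mapsto K*\!\cdot\,(\chi\nabla\bw)$. They gain one derivative in $W^{k,p}(\{|x|\le3\})$ for $1<p<\infty$. The convolution in time of a polynomial with $e^{\beta s}$, $\beta>0$, is $O(e^{\beta s})$. Hence Duhamel's formula upgrades, one derivative at a time, the bounds in $L^2$ and in $L^{4/3}(\{|x|\le3\})$ that follow from Proposition \ref{prop:vortex}(ii). Once the adjoint solution is estimated in $W^{4,4/3}(\{|x|\le3\})$, its source term is estimated in $C^2(\R^2)$.
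\end{proof}

The next lemma allows us to add a small drift and a small viscosity without losing derivatives.

\begin{lemma}\label{lem:linear}
Let $\operatorname{div}v=0$ and $\nu'\ge0$, and let $\delta$ be a real solution, for $s\ge s_0$, of
$$
\partial_s\delta+(\bar u+v)\cdot\nabla\delta+(K*\delta)\cdot\nabla\bw=\nu'\Delta\delta+f.
$$
Set $b=\langle\delta,\phi^*\rangle$, $h=\delta-\Pi\delta$ and $G=(\nu'+\|v\|_{L^\infty(\cA)})\|\delta\|+\|v\delta\|_{L^1(\R^2\setminus\cA)}$. Then
\begin{align}
|b'-\lambda b-\langle f,\phi^*\rangle|&\lesssim G,\label{eq:b}\\
\|h(s)\|&\lesssim e^{\mu(s-s_0)/2}\|h(s_0)\|+\int_{s_0}^se^{\mu(s-s')/2}(G+\|f\|)\dif s'.\label{eq:h}
\end{align}
\end{lemma}
\begin{proof}
Testing the equation with $\phi^*$ gives \eqref{eq:b}. Testing it at time $s'$ with $e^{(s-s')L^*}(\mathrm{Id}-\Pi^*)\chi$ and using Lemma \ref{lem:smooth}, we get
\begin{equation}\label{eq:weak}
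|\langle h(s),\chi\rangle|\le C_\chi\Big(e^{\mu(s-s_0)/4}\|h(s_0)\|+\int_{s_0}^se^{\mu(s-s')/4}(G+\|f\|)\dif s'\Big)
\end{equation}
for each $\chi\in C_c^\infty$. Next, $h$ solves
$$
\partial_sh+(\bar u+v)\cdot\nabla h-\nu'\Delta h=-(K*h)\cdot\nabla\bw+f-2\Re\big((b'-\lambda b)\phi+bv\cdot\nabla\phi-\nu'b\Delta\phi\big).
$$
The left-hand side does not increase $L^p$ norms, so
$$
\tfrac{\dif}{\dif s}\|h\|\le\|(K*h)\cdot\nabla\bw\|+C(G+\|f\|).
$$
The set $\{K(x-\cdot):|x|\le2\}$ is compact in $L^{4/3}+C_0$, where $C_c^\infty$ is dense. Hence there are finitely many $\chi_j\in C_c^\infty$ such that
$$
\|(K*h)\cdot\nabla\bw\|\le\tfrac\mu4\|h\|+C\sum_j|\langle h,\chi_j\rangle|.
$$
Now \eqref{eq:h} follows from \eqref{eq:weak} and Gr\"onwall's inequality.
\end{proof}

\begin{prop}\label{prop:orbit}
There is a solution $W\in C(\R;H^4)$ of the Euler equation $\partial_sW+(K*W)\cdot\nabla W=0$, with zero mean, such that
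$$
\|W(s)-\bw-2\Re(e^{\lambda s}\phi)\|_{H^4}\lesssim e^{2\mu s}\qquad(s\le0).
$$
Its support lies in $\cA$ for $s$ sufficiently negative, and in $\{|x|\le C(1+s_+)\}$ for all $s$. Moreover, $\|\nabla K*W(s)\|_{L^\infty}\lesssim e^{Cs_+}$.
\end{prop}
\begin{proof} See Appendix \ref{app:orbit}. \end{proof}

We introduce the quadrupole moment of this orbit, its Laplace transform, and a weight:
$$
M(\sigma)=\int x^2W(\sigma,x)\dif x,\qquad
F(z)=\int_\R e^{-z\sigma}M(\sigma)\dif\sigma,\qquad
\fw(\sigma)=\begin{cases}e^{\mu\sigma/2}&\sigma\le0,\\(1+\sigma)^2&\sigma\ge0.\end{cases}
$$
The function $M$ is $C^1$ and $|M|\lesssim\fw$. As $\sigma\to-\infty$ we have $M(\sigma)=m_\phi e^{\lambda\sigma}+O(e^{2\mu\sigma})$, with $m_\phi=\int x^2\phi\neq0$. Therefore $F$ is holomorphic in $0<\Re z<\mu$, and $F(z)-m_\phi/(\lambda-z)$ extends holomorphically to $0<\Re z<2\mu$. In particular $F\not\equiv0$, and
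\begin{equation}\label{eq:zeros}
\text{the zeros of }q\mapsto F(q\lambda)\text{ are isolated in }(0,1).
\end{equation}

We fix a large constant $s_*$ such that $M(-s_*)\ne0$ and $\operatorname{supp}W(s)\subset\cA$ for $s\le-s_*$. It is enlarged once more in Section \ref{sec:stage2}, in terms of $\bw$ only. Finally, any $B\in\C\setminus\{0\}$ can be written as
$$
B=\vartheta(B)\,e^{-\lambda\tau(B)},\qquad \tau(B)=\mu^{-1}\log(1/|B|),\qquad|\vartheta(B)|=1 .
$$
If $B$ is multiplied by $1+O(\kappa)$, with $\kappa$ small, then $\tau(B)$ and $\vartheta(B)$ change by $O(\kappa)$.

\section{The nested vortices}\label{sec:nested}

\subsection{The initial datum}
By \eqref{eq:zeros} there is a sequence in $(0,1/2]$ that tends to zero and on which $F(q\lambda)\neq0$. Repeating each of its terms sufficiently many times, we obtain $q_n\to0$ such that, for large $n$,
\begin{equation}\label{eq:q}
q_n\ge n^{-1/4},\qquad |F(q_n\lambda)|\ge 1/n .
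\end{equation}
We also have $|F(q_n\lambda)|\lesssim q_n^{-3}\le n$. We define
$$
A_1=1,\qquad A_{n+1}=A_n/q_n,\qquad \ell_{n+1}=A_n/n^2,\qquad r_n=e^{-\ell_n},
$$
and
$$
\omega^\circ(x)=\sum_{n\ge n_0}A_n\,\bw(x/r_n).
$$
The integer $n_0$ is a large constant that depends only on the objects fixed so far. All indices below are at least $n_0$. We will use without further mention that, as $n\to\infty$,
\begin{equation}\label{eq:scales}
\ell_{n+1}/\ell_n\to\infty,\qquad (\log\ell_n)/n\to\infty,\qquad A_n\le A_{n+1}\le n^3\ell_n\le\ell_n^2 .
\end{equation}
Thus $e^{Cn}\ll\ell_n$, $\ell_n^C\ll r_n^{-1/C}$ and $r_{n+1}\ll r_n^C$ for any fixed $C$. The supports in the sum are disjoint, and \eqref{eq:logbound} follows from \eqref{eq:scales}.

\subsection{Decomposition of the solution}
From here to the end of Section \ref{sec:step} the path $\Xi$ is fixed. We assume that $\eps$ is small, $0<\nu\le\eps$, $0\le t\le1$, and
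\begin{equation}\label{eq:Xi}
1+\sup_{t\ge0}\frac{|\Xi(t)|_*}{1+t}\le\eps^{-1/10}.
\end{equation}
The level at which the cascade starts is the integer $N$ defined by
\begin{equation}\label{eq:N}
r_{N+1}<\eps^{2/5}\le r_N .
\end{equation}
For $n\le N$ we define the direct seed and its majorant by
\begin{equation}\label{eq:D}
D_n=\frac{\gamma_1\eps}{A_n}\int_0^\infty e^{-\lambda s}Z\big(\Xi(s/A_n)\big)\dif s,
\qquad
\bD_n=\frac\eps{A_n}\Big(A_n^{-1/2}+\sup_{s\ge0}\frac{|\Xi(s/A_n)|_*}{1+s}\Big).
\end{equation}
They satisfy
\begin{equation}\label{eq:Dbounds}
|D_n|\lesssim\bD_n,\qquad n\eps^2\le\eps A_n^{-3/2}\le\bD_n\le\eps^{9/10}\le r_n^2 .
\end{equation}

We write $\omega=\zeta+\sum_n\omega_n$, where $\omega_n$ solves the linear equation
$$
\partial_t\omega_n+u\cdot\nabla\omega_n=\nu\Delta\omega_n,\qquad\omega_n(0)=A_n\bw(\cdot/r_n).
$$
We call $\omega_n$ the \emph{vortex} $n$, and $\omega_n^\sharp=\sum_{k\ge n}\omega_k$ the \emph{cluster} $n$. They have zero mean, and the $L^p$ norms of $\omega_n$ do not increase. Hence
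\begin{equation}\label{eq:crude}
\|\omega_n^\sharp\|_{L^1}\lesssim A_nr_n^2,\qquad\|K*\omega_n^\sharp\|_{L^\infty}\lesssim A_nr_n .
\end{equation}
The difference $\zeta-\eps\Xi$ solves the same linear equation with zero datum and source $\eps(\nu\Delta\Xi-u\cdot\nabla\Xi)$. Together with \eqref{eq:crude} and \eqref{eq:Xi}, this gives $\|u\|_{L^\infty}\le1$ and, for $n\le N$ and $s=A_nt$,
\begin{equation}\label{eq:zeta}
\|\zeta-\eps\Xi\|_{L^1\cap L^\infty}\lesssim t\,A_n\bD_n(1+s),
\qquad
\|K*\zeta\|_{L^\infty}\lesssim\min\{\eps^{9/10},A_n\bD_n(1+s)\}.
\end{equation}

Each vortex is observed from a frame that moves with the flow outside it:
$$
U_n=K*\Big(\zeta+\sum_{k<n}\omega_k\Big),\qquad\dot X_n=U_n(t,X_n),\qquad X_n(0)=0 .
$$
For $n\le N$ we set $w_n(s,x)=A_n^{-1}\omega_n(s/A_n,X_n+r_nx)$, and we define $w_n^\sharp$ from $\omega_n^\sharp$ in the same way. Then
$$
\partial_sw_n+(K*w_n+e_n)\cdot\nabla w_n=\nu_n\Delta w_n,\qquad w_n(0)=\bw,\qquad\nu_n=\frac\nu{A_nr_n^2},
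$$
where $e_n=\eout_n+\ein_n$ is given by
$$
\eout_n=\frac{U_n(X_n+r_nx)-U_n(X_n)}{A_nr_n},\qquad\ein_n=K*(w_n^\sharp-w_n).
$$
By \eqref{eq:N} and \eqref{eq:crude},
\begin{equation}\label{eq:small}
\nu_n(1+s)\lesssim\eps^{1/5}\le r_n^{1/2},\qquad\|\ein_n\|_{L^\infty}\le r_n .
\end{equation}
We compare $w_n$ with the laminar solution $\bw^s=e^{\nu_ns\Delta}\bw$. The perturbation $p_n=w_n-\bw^s$ has zero datum and solves
\begin{equation}\label{eq:p}
\partial_sp_n+(K*w_n+e_n)\cdot\nabla p_n+(K*p_n+e_n)\cdot\nabla\bw^s=\nu_n\Delta p_n .
\end{equation}
We denote $\alpha_n=\|p_n\|$.

\subsection{Confinement}
Let $\mathsf B$ be an auxiliary planar Brownian motion. We call \emph{particles} the solutions of $\mathrm dx=u\dif t+\sqrt{2\nu}\dif\mathsf B$. Their flow preserves area, and $\omega_n(t)$ is the expectation of $\omega_n(0)$ transported by this flow. Since $\nu\le\eps$, the event
$$
\mathcal E=\Big\{\sup_{t\le1}|\sqrt{2\nu}\,\mathsf B_t|\le\eps^{9/20}\Big\}
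$$
fails with probability at most $C\exp(-\eps^{-1/10}/8)$.

We say that a vortex or a cluster is \emph{confined} to a set at time $t$ if, on $\mathcal E$, all the particles issued from its initial support lie in that set at time $t$. Its restriction to the complement is then $O(\eps^{50})$ in $L^4$ and in $L^1((1+|x|^2)\dif x)$, even after any of the rescalings above. We call such terms \emph{negligible}. The parts of $\bw^s$, of its gradient and of its velocity outside $\cA$ are negligible too. Every estimate below has a term larger than $\eps^{10}$ on its right-hand side, and negligible terms are absorbed into it without mention.

On $\mathcal E$, the path $x-\sqrt{2\nu}\,\mathsf B$ stays within $\eps^{9/20}$ of the particle $x$ and moves with velocity $u(t,x)$. This yields the following two criteria.

\medskip\noindent
\textbf{(C1)} \emph{Let $n\le N$. The vortex $w_n$ stays confined to $\cA$ as long as $\int(\alpha_n+\sup_\cA|e_n|)\dif s$ is below a small constant. During this time $\frac{\mathrm d}{\mathrm ds}\alpha_n\lesssim\alpha_n+\sup_\cA|e_n|$.}

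Indeed, $K*\bw^s$ is tangent to circles. The radial speed of the above paths is therefore $O(\alpha_n+\sup_\cA|e_n|+\eps^{9/20}/r_n)$, and $A_n\eps^{9/20}/r_n\le\ell_n^2r_n^{1/8}$ is small. The last claim follows from \eqref{eq:p}.

\medskip\noindent
\textbf{(C2)} \emph{Suppose that $|U_j(x)-U_j(X_j)|\lesssim\Upsilon(t)|x-X_j|+\eps^{9/10}$ on a disc centered at $X_j$, with $\int\Upsilon\dif t\lesssim1$. If the cluster $j$ is confined within distance $d$ of $X_j$ at time $t'$, then at time $t\ge t'$ it is confined within distance}
$$
C\big(d+A_jr_j(t-t')+\eps^{9/20}\big),
$$
\emph{as long as this is smaller than the radius of the disc.}

This follows from \eqref{eq:crude} and Gr\"onwall's inequality.

\medskip
We also record that the dipole moment $J_j=\int x\,\omega_j^\sharp\dif x$ vanishes initially and satisfies
\begin{equation}\label{eq:dipole}
\dot J_j=\int\big(U_j(x)-U_j(X_j)\big)\,\omega_j^\sharp\dif x ,
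\end{equation}
because $K$ is odd and $\omega_j^\sharp$ has zero mean.

\subsection{The outer vortices}
We fix $n\le N$ and use the time $s=A_nt$. The vortices $k<n$ are much slower than the vortex $n$, so a rough estimate is enough for them. We define
$$
Y=\sum_{k<n}A_k\alpha_k,\qquad\fs=\sup_{|x|\ge4}|K*w_n^\sharp|,
$$
all quantities being evaluated at the same physical time $t$. By \eqref{eq:crude}, $\fs\lesssim1$ always.

\begin{lemma}\label{lem:outer}
Let $E(s)=Se^{\mu s}$ with $S\ge\bD_n$. Assume that $\fs\le\ell_nE\le\ell_n^2$ on $[0,s_0]$, where $s_0\le A_n$. Then the following holds on this interval.
\begin{enumerate}[(i)]
\item $Y\lesssim q_{n-1}A_n\bD_ne^{\mu s/4}+r_n^{3/4}\ell_nE$ and $Y\le r_n^{2/3}$. Each $w_k$ with $k<n$ is confined to $\cA$, and $|X_k|\lesssim r_n^{2/3}$ for $k\le n$.
\item For $|x|\le2r_n^{1/2}$ we have $|U_n(x)-U_n(X_n)|\lesssim Y|x-X_n|+\|K*\zeta\|_{L^\infty}$.
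\item For $|x|\le4$ we have
$$
\eout_n=\frac\eps{A_n}\nabla(K*\Xi)(t,0)\,x+O\big(q_{n-1}\bD_ne^{\mu s/4}+r_n^{2/3}E\big).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by continuity, assuming that $Y\le2r_n^{2/3}$ and that each $w_k$, $k<n$, is confined to $\cA$. In the hole of the vortex $j<n$, the field $K*\omega_j$ has size $O(A_jr_j\alpha_j)$ and Lipschitz constant $O(A_j\alpha_j)$. Hence $|\dot X_k|\lesssim Y+\eps^{9/10}\lesssim r_n^{2/3}$ for $k\le n$. In particular, each of these centers, with the annulus around it, stays in the holes of all larger vortices. So does the disc $|x|\le2r_n^{1/2}$, which gives (ii).

For the noise we split $K*\zeta=\eps K*\Xi+K*(\zeta-\eps\Xi)$. The first term has $C^2$ norm $O(\eps|\Xi|_*)$. The second is log-Lipschitz, with constant given by \eqref{eq:zeta}. Since $t\ell_n\le q_{n-1}s$, for $k\le n$ and $|x|\le4$ we get
\begin{equation}\label{eq:noisefield}
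\frac{K*\zeta(X_k+r_kx)-K*\zeta(X_k)}{r_k}=\eps\nabla(K*\Xi)(t,0)\,x+O\big(A_n\bD_n(1+s)(r_k^{2/3}+q_{n-1}s)\big).
\end{equation}

Let $k<n$. We list the contributions to $A_k\sup_\cA|e_k|$.
\begin{itemize}
\item A vortex $j<k$ contributes $O(A_j\alpha_j)$.
\item A vortex $j$ with $k<j<n$ contributes $O(A_j\alpha_jr_j/r_k)$.
\item The cluster $n$ contributes $O(A_nr_n\fs/r_k)=O(r_n^{3/4}\fs)$.
\item The noise contributes $O(A_n\bD_n(1+s)^2)$, by \eqref{eq:noisefield}.
\end{itemize}
By (C1), and since $\sum_{k<n}A_k\le2q_{n-1}A_n$,
$$
\frac{\mathrm dY}{\mathrm ds}\lesssim q_{n-1}\big(Y+A_n\bD_n(1+s)^2+r_n^{3/4}\ell_nE\big).
$$
As $q_{n-1}$ is small, this gives the first bound in (i). By \eqref{eq:Dbounds}, $\bD_ne^{\mu s/4}\le\bD_n^{3/4}E^{1/4}\le r_n^{3/2}\ell_n$, and hence $Y\le r_n^{2/3}$. Moreover $A_k(\alpha_k+\sup_\cA|e_k|)\lesssim r_n^{2/3}$, so confinement persists by (C1). This closes the continuity argument.

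Finally, the outer vortices contribute $O(Y/A_n)$ to $\eout_n$. Thus (iii) follows from (i) and from \eqref{eq:noisefield} with $k=n$.
\end{proof}

\section{One step of the cascade}\label{sec:step}

Let $n\le N$ and $B_n\in\C$ with $\eps^2\le|B_n|\le r_n$. We set
$$
t_n=\tau(B_n)/A_n,\qquad\vartheta_n=\vartheta(B_n),\qquad\sigma=A_n(t-t_n).
$$
We say that \emph{the vortex $n$ breaks with seed $B_n$} if the following holds.
\begin{enumerate}
\item[(B1)] For $t\ge0$ and $\sigma\le-s_*$, the cluster $w_n^\sharp$ is confined to $\{|x|\le3\}$, and $\fs\le e^{\mu\sigma/2}$.
\item[(B2)] For $|\sigma|\le n$, we have $\big|\int x^2w_n^\sharp\dif x-\vartheta_nM(\sigma)\big|\le e^{-n}$.
\item[(B3)] For $t\ge0$ and $\sigma\le n$, the conclusions of Lemma \ref{lem:outer} hold for some $S$, and $w_n^\sharp$ is confined to $\{|x|\le C(1+\sigma_+)\}$.
\end{enumerate}
The transmission coefficient between consecutive vortices is
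$$
c_n=\gamma_2\,(r_{n+1}/r_n)^4F(q_n\lambda).
$$
By \eqref{eq:q} and \eqref{eq:scales}, $\log(1/|c_n|)=(4+o(1))\ell_{n+1}$.

\begin{prop}\label{prop:step}
Let $n\le N$. If $n=N$, set $I_n=0$. If $n<N$, assume that the vortex $n+1$ breaks with seed $B_{n+1}$ and that $t_{n+1}\le1/2$, and set
$$
I_n=c_n\,\vartheta_{n+1}\,e^{-\lambda A_nt_{n+1}} .
$$
Let $S=\bD_n+|I_n|$. Then there is $B_n\in\C$ with
\begin{equation}\label{eq:seed}
|B_n-D_n-I_n|\lesssim n^{-2}|I_n|+q_{n-1}\bD_n
\end{equation}
and with the following property. If $|B_n|\ge S/n$, then the vortex $n$ breaks with seed $B_n$, and
\begin{equation}\label{eq:tn}
t_n\le t_{n+1}+Cn^{-2},\qquad\text{where }t_{N+1}:=0 .
\end{equation}
\end{prop}

The proof has three stages. We drop the index $n$ from $w,p,\alpha,e,B,D,\bD,I,r,\ell$ and $q$, and we write
$$
\rho=r_{n+1}/r_n,\qquad E(s)=Se^{\mu s},\qquad\eta=r^{1/10}.
$$
Notice that $\eps^2\le S/n$ and $S\lesssim r^2$. We also have $\tau(S)/A_n\le t_{n+1}+Cn^{-2}$. For $n<N$ this follows from $S\ge|I|$. For $n=N$ it follows from $S\ge\eps^2$ and \eqref{eq:N}. This proves \eqref{eq:tn}, and shows that all the times considered below satisfy $t\le1$.

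\subsection{The linear stage}
Let $s_1$ be defined by $E(s_1)=\eta$. We show by continuity that
\begin{equation}\label{eq:boot}
\alpha+\fs\le\ell E\qquad\text{on }[0,s_1].
\end{equation}
Assume that \eqref{eq:boot} holds up to some time. Then Lemma \ref{lem:outer} applies, and gives $|\eout|\lesssim E$ for $|x|\le4$. By \eqref{eq:small} and (C1), $w$ is confined to $\cA$.

\medskip\noindent\emph{The inner field.}
The rescaled center $x_*=(X_{n+1}-X_n)/r$ moves with velocity $K*w+\eout$, so $|x_*|\lesssim\ell\eta$. For $|x-X_{n+1}|\le ar/10$ we have, as in Lemma \ref{lem:outer}(ii),
\begin{equation}\label{eq:Un1}
|U_{n+1}(x)-U_{n+1}(X_{n+1})|\lesssim(Y+A_n\alpha)|x-X_{n+1}|+\|K*\zeta\|_{L^\infty}.
\end{equation}
Thus (C2) applies to the cluster $n+1$, which is confined within distance
$$
d\lesssim A_{n+1}r_{n+1}+\eps^{9/20}\ll r
$$
of $X_{n+1}$. By \eqref{eq:dipole}, \eqref{eq:Un1} and \eqref{eq:zeta}, $|J_{n+1}|\lesssim\ell^Cr_{n+1}^2E$. We now expand $\ein$ in multipoles on $\{|x|\ge a/2\}$. The monopole vanishes, and the dipole contributes $O(|J_{n+1}|/(A_nr^3))=O(r^{2/3}E)$.

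If $n=N$, then by \eqref{eq:N} and \eqref{eq:Dbounds} the remaining terms are bounded by
$$
C\,\frac{A_{N+1}r_{N+1}^2d^2}{A_Nr_N^4}\lesssim r_{N+1}^{19/10}\big(r_{N+1}^2+\eps^{9/10}\big)\lesssim\eps^{3/2}\le r^{2/3}\bD .
$$
This is all that we need to know about the vortices beyond the level $N$.

If $n<N$, we set
$$
\sigma'=A_{n+1}(t-t_{n+1}),\qquad m(\sigma')=\int x^2w_{n+1}^\sharp\dif x,\qquad\bar m=q^{-1}\rho^4\,\fw(\sigma').
$$
For $\sigma'\le-s_*$, property (B1) and the Cauchy estimates show that the $j$-th multipole moment of $w_{n+1}^\sharp$ is $O(4^j\fw(\sigma'))$. For $\sigma'\ge-s_*$, we apply (C2) from the time $\sigma'=-s_*$, and find that $w_{n+1}^\sharp$ is confined to $\{|x|\le C(1+|\sigma'|)\}$. In both cases $|m|\lesssim\fw$, and the terms beyond the quadrupole contribute $O(\ell^C\rho\,\bar m)$ to $\ein$.

Taking into account the shift $x_*$, and setting $m=\bar m=0$ if $n=N$, we arrive at
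\begin{equation}\label{eq:ein}
\overline{\ein(s,x)}=\frac{q^{-1}\rho^4\,m(\sigma')}{2\pi i\,x^3}+O\big(\ell^C\eta\,\bar m+r^{2/3}E\big),\qquad|x|\ge a/2 .
\end{equation}
Since $|I|e^{\mu s}=|c_n|e^{\mu q\sigma'}\gtrsim n^{-1}\rho^4e^{\mu q\sigma'}$ and $q\ge n^{-1/4}$, we have
\begin{equation}\label{eq:mbar}
\bar m\lesssim n^2E,\qquad\int_0^\infty e^{-\mu s}\bar m\dif s\lesssim n^2S,\qquad\bar m\lesssim n^2\rho^2E^{1/2}.
\end{equation}
Let $\fe=\sup_\cA|e|$. By Lemma \ref{lem:outer}(iii) and \eqref{eq:ein}, $\fe\lesssim\bD e^{\mu s/4}+\bar m+r^{2/3}E$. Therefore
\begin{equation}\label{eq:ebounds}
\fe\lesssim n^2E,\qquad\int e^{-\mu s}\fe\dif s\lesssim n^2S,\qquad\fe\lesssim r^{1/2}E^{1/2}.
\end{equation}

\medskip\noindent\emph{The perturbation.}
Equation \eqref{eq:p} has the form of Lemma \ref{lem:linear} for $\delta=p$, with
$$
v=K*(p+\bw^s-\bw)+e,\qquad f=-e\cdot\nabla\bw-(K*p+e)\cdot\nabla(\bw^s-\bw).
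$$
By \eqref{eq:boot}, \eqref{eq:ebounds} and \eqref{eq:small}, we have $G+\|f+e\cdot\nabla\bw\|\lesssim\ell^C\eta E$. Since $s\le A_n\le\ell^2$, the estimate \eqref{eq:b} gives
\begin{equation}\label{eq:bformula}
e^{-\lambda s}b(s)=-\int_0^se^{-\lambda s'}\langle e\cdot\nabla\bw,\phi^*\rangle\dif s'+O(\ell^C\eta S).
\end{equation}
By the first two bounds in \eqref{eq:ebounds} and by \eqref{eq:h}, we get $\alpha\lesssim|b|+\|h\|\lesssim n^2E$. By \eqref{eq:ein} and \eqref{eq:mbar}, also $\fs\lesssim n^2E$. Since $n^2\ll\ell$, this proves \eqref{eq:boot}. The third bound in \eqref{eq:ebounds} and \eqref{eq:h} give in addition
\begin{equation}\label{eq:hs1}
\|h(s_1)\|\lesssim\ell^C\eta^2 .
\end{equation}

\medskip\noindent\emph{The seed.}
We define $B=e^{-\lambda s_1}b(s_1)$. We insert Lemma \ref{lem:outer}(iii) and \eqref{eq:ein} into \eqref{eq:bformula}, and use Proposition \ref{prop:vortex}(iii). This gives
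$$
B=\frac{\gamma_1\eps}{A_n}\int_0^{s_1}e^{-\lambda s}Z(\Xi(s/A_n))\dif s
+\gamma_2\frac{\rho^4}{q}\int_0^{s_1}e^{-\lambda s}m(\sigma')\dif s+O(q_{n-1}\bD+\ell^C\eta S).
$$
The first term is $D+O(\bD e^{-\mu s_1/2})=D+O(q_{n-1}\bD)$. If $n<N$, let $\tau'=A_{n+1}t_{n+1}$. The second term equals
$$
\gamma_2\rho^4e^{-\lambda A_nt_{n+1}}\int_{-\tau'}^{s_1/q-\tau'}e^{-q\lambda\sigma'}m(\sigma')\dif\sigma' .
$$
The interval of integration contains $[-n,n]$. Indeed, $\tau'\ge n$ because $|B_{n+1}|\le r_{n+1}$. Moreover, because $|B_{n+1}|\ge\eps^2$,
$$
E\big(q(\tau'+n)\big)\lesssim e^n\big(\eps^{9/10-2q}+n\rho^4\big)\ll\eta .
$$
On $[-n,n]$ we use (B2) for the vortex $n+1$. Outside this interval we use $|m|+|M|\lesssim\fw$. Since $qn\ge n^{3/4}$, the integral equals $\vartheta_{n+1}F(q\lambda)+O(e^{-\sqrt n})$. By \eqref{eq:q}, the second term is thus $I(1+O(n^{-2}))$. This proves \eqref{eq:seed}.

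From now on we assume that $|B|\ge S/n$. Since also $|B|\lesssim S$, we have $\eps^2\le|B|\le r$. With $\sigma=s-\tau(B)$,
\begin{equation}\label{eq:Esigma}
e^{\mu\sigma}\lesssim E\le ne^{\mu\sigma}.
\end{equation}
In particular, $\sigma<-n$ at $s=s_1$, and $E\le\ell$ for $\sigma\le n$. On $[0,s_1]$, the bound $\fs\le\ell E\le e^{\mu\sigma/2}$ and the confinement found above give (B1) and (B3).

\subsection{The weakly nonlinear stage}\label{sec:stage2}
We now consider $s\ge s_1$ with $\sigma\le-s_*$. Choose $\theta_0$ with $e^{2i\theta_0}=\vartheta(B)$, and let
$$
W_B(s,x)=W(\sigma,e^{-i\theta_0}x),\qquad P=W_B-\bw,\qquad\delta=p-P .
$$
Then $P=2\Re(Be^{\lambda s}\phi)+O(e^{2\mu\sigma})$ in $H^4$, and $\int x^2W_B=\vartheta(B)M(\sigma)$. By the definition of $B$ and by \eqref{eq:hs1}, $\|\delta(s_1)\|\lesssim\ell^C\eta^2$.

We assume by continuity that $\|\delta\|\le e^{\mu\sigma}$. Then $\alpha\lesssim e^{\mu\sigma}$, and $\fs\lesssim e^{\mu\sigma}$ by \eqref{eq:small}. Hence Lemma \ref{lem:outer} applies, and its part (ii) gives $|e|\le r^{1/2}$ for $|x|\le4$. The integral of $\alpha$ in time is $O(e^{-\mu s_*})$. If $s_*$ is large, $w$ stays confined to $\cA$ by (C1), and $|x_*|\le a/10$. By \eqref{eq:Un1} and (C2), the cluster $n+1$ stays confined to the hole.

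Let $\bar\delta=\bw^s-\bw$. Subtracting the equations, we see that $\delta$ satisfies the equation of Lemma \ref{lem:linear} with $v=K*(\bar\delta+P+\delta)+e$ and
$$
f=-e\cdot\nabla\bw-(K*\delta+e)\cdot\nabla(\bar\delta+P)-(K*P)\cdot\nabla\bar\delta-(K*\bar\delta)\cdot\nabla P+\nu_n\Delta P .
$$
By \eqref{eq:small}, $G+\|f\|\lesssim e^{-\mu s_*}\|\delta\|+r^{1/2}$, with a constant independent of $s_*$. Lemma \ref{lem:linear} then gives
$$
\|\delta(s)\|\lesssim e^{\mu(s-s_1)}\|\delta(s_1)\|+\int_{s_1}^se^{\mu(s-s')}\big(e^{-\mu s_*}\|\delta\|+r^{1/2}\big)\dif s' .
$$
We fix $s_*$ so large that Gr\"onwall's inequality yields the growth rate $3\mu/2$. By \eqref{eq:Esigma}, $e^{\mu(s-s_1)}\le ne^{\mu\sigma}/\eta$. Therefore
\begin{equation}\label{eq:stage2}
\|\delta(s)\|\lesssim\ell^C\eta^2e^{3\mu(s-s_1)/2}\lesssim\ell^C\eta^{1/2}e^{3\mu\sigma/2},
\qquad\text{so that}\qquad\|\delta(s)\|\le r^{1/25}e^{\mu\sigma}.
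\end{equation}
This closes the continuity argument. We have shown that $\fs\lesssim e^{\mu\sigma}$ with a constant independent of $s_*$, so (B1) holds for large $s_*$. Property (B3) holds on this interval as well. So does (B2), by \eqref{eq:stage2}, because $\bw^s$ is radial and $\|w^\sharp-w\|_{L^1}\lesssim\rho^2/q$.

\subsection{The nonlinear stage}
Finally, let $-s_*\le\sigma\le n$. Now $\fs\lesssim1\lesssim E$, so Lemma \ref{lem:outer} applies. By its part (ii) and by (C2), $w^\sharp$ is confined to $\{|x|\le C(1+\sigma_+)\}$, which completes the proof of (B3). On this disc we have $|e|\le r^{1/2}$.

We compare the velocities in $L^2$. Let $V=K*(w-W_B)$. For $g$ with zero mean, $\|K*g\|_{L^2}\lesssim\|g\|_{L^2}+\||x|g\|_{L^1}$. Hence \eqref{eq:stage2} and \eqref{eq:small} give $\|V\|_{L^2}\lesssim r^{1/25}$ at $\sigma=-s_*$. The field $K*w$ solves the Navier--Stokes equation with force $-K*\operatorname{div}(ew)$, and the operator $K*\operatorname{div}$ is bounded on $L^2$. The usual energy estimate gives
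$$
\frac{\mathrm d}{\mathrm ds}\|V\|_{L^2}^2\lesssim\|\nabla K*W_B\|_{L^\infty}\|V\|_{L^2}^2+\|ew\|_{L^2}\|V\|_{L^2}+\nu_n\|w\|_{L^2}\|w-W_B\|_{L^2}.
$$
By Proposition \ref{prop:orbit}, the right-hand side is $O(e^{Cn}\|V\|_{L^2}^2+r^{1/2})$. By \eqref{eq:scales},
$$
\|V\|_{L^2}\lesssim r^{1/25}\exp(Ce^{Cn})\le r^{1/30}.
$$
We test $w-W_B=\operatorname{curl}V$ with $x^2$ times a cutoff at radius $Cn$, and we use again that $\|w^\sharp-w\|_{L^1}\lesssim\rho^2/q$. The error in (B2) is then $O(n^Cr^{1/30})$, which is smaller than $e^{-n}$. This concludes the proof of Proposition \ref{prop:step}. \qed

\section{The limit law}\label{sec:law}

We now let $\Xi$ be random, of type (N1) or (N2). Throughout this section $o(1)$ denotes a quantity that tends to zero as $\eps\to0$, that is, as $N\to\infty$, uniformly in $0<\nu\le\eps$.

\subsection{The first two steps}
We define the approximate seeds at the level $N-1$ by
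$$
I^\circ=c_{N-1}\,\vartheta(D_N)\,e^{-\lambda q_{N-1}\tau(D_N)},\qquad B^\circ=D_{N-1}+I^\circ .
$$
Let $\kappa=\max\{q_{N-1},q_{N-2}\}^{1/4}$, so that $\kappa=o(1)$ and $\kappa\ge N^{-1/16}$. Let $\mathcal G$ be the event on which \eqref{eq:Xi} holds and
\begin{equation}\label{eq:good}
|D_N|\ge\kappa\bD_N,\qquad|D_{N-1}|\ge\kappa\bD_{N-1},\qquad|B^\circ|\ge\kappa\,(|D_{N-1}|+|I^\circ|).
\end{equation}

\begin{lemma}\label{lem:prob}
We have $\mathbb P(\mathcal G)=1-o(1)$. There is a function $\varpi$, with $\varpi(l)\to0$ as $l\to0$, such that for all small $\eps$ and every arc $\Gamma$ of length $l$ in the unit circle,
$$
\mathbb P\big(\vartheta(B^\circ)\in\Gamma\big)\le\varpi(l).
$$
If the noise is isotropic, then $\vartheta(B^\circ)$ is uniformly distributed.
\end{lemma}
\begin{proof}
In case (N1) we have $D_n=\gamma_1\eps Z(\xi)/(\lambda A_n)$, and we set $\mathbf z=Z(\xi)\in\C$. In case (N2), an integration by parts gives
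$$
D_n=\frac{\gamma_1\eps}{\lambda A_n^{3/2}}\,z_n,\qquad z_n=A_n^{1/2}\sum_jZ(\xi_j)\int_0^\infty e^{-\lambda A_nt}\dif\beta_j(t),
$$
and we set $\mathbf z=(z_N,z_{N-1})\in\C^2$. The Gaussian variable $z_n$ has a law independent of $n$. This law is nondegenerate in $\C$, because $\lambda\notin\R$ and some $Z(\xi_j)\ne0$. The covariance of $z_N$ and $z_{N-1}$ is $O(q_{N-1}^{1/2})$. In both cases, therefore, the laws of $\mathbf z$ are tight and uniformly absolutely continuous for small $\eps$.

The left-hand side of \eqref{eq:Xi} is almost surely finite. The ratio $|D_n|/\bD_n$ is bounded below by an almost surely positive variable whose law does not depend on $n$ or $\eps$. In case (N2) this follows from Brownian scaling. Hence \eqref{eq:Xi} and the first two conditions in \eqref{eq:good} hold with probability $1-o(1)$.

The third condition can fail only if $|D_{N-1}|/|I^\circ|\in[1-3\kappa,1+3\kappa]$. When $\mathbf z$ is multiplied by $y>0$, this ratio is multiplied by $y^{1-q_{N-1}}$. The exceptional set thus meets each ray in a set of logarithmic measure $O(\kappa)$. Its Lebesgue measure in any fixed ball is $o(1)$, and so is its probability.

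When $\mathbf z$ is multiplied by $e^{i\theta}$, so are $B^\circ$ and $\vartheta(B^\circ)$. Hence the set $\{\vartheta(B^\circ)\in\Gamma\}$ occupies a fraction $l/2\pi$ of the Lebesgue measure of any ball centered at the origin. This gives $\varpi$. Finally, rotating $\Xi$ by an angle $\theta$ multiplies $\mathbf z$ by $e^{2i\theta}$, which proves the last claim.
\end{proof}

On $\mathcal G$, Proposition \ref{prop:step} with $n=N$ gives $B_N=D_N(1+O(\kappa^3))$. Thus $|B_N|\ge\bD_N/N$, and the vortex $N$ breaks. It follows that $I_{N-1}=I^\circ(1+O(\kappa^3))$. A second application of the proposition, together with \eqref{eq:good}, gives
\begin{equation}\label{eq:BN1}
B_{N-1}=B^\circ(1+O(\kappa^2)),\qquad|B_{N-1}|\gtrsim\kappa^2(\bD_{N-1}+|I_{N-1}|).
\end{equation}
Since $\kappa^2\gg1/N$, the vortex $N-1$ breaks too, and $t_{N-1}\lesssim N^{-2}$.

\subsection{The remaining steps}
We claim that on $\mathcal G$ every vortex $n\le N$ breaks, and that for $n\le N-2$
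\begin{equation}\label{eq:recursion}
B_n=c_n\,\vartheta_{n+1}\,e^{-\lambda A_nt_{n+1}}\big(1+O(n^{-2})\big).
\end{equation}
We argue by downward induction. Let $n\le N-2$. By \eqref{eq:tn}, $t_{n+1}\le C\sum_{k=n+1}^Nk^{-2}\le1/2$. Therefore
$$
\log\frac1{|I_n|}=\mu A_nt_{n+1}+\log\frac1{|c_n|}\lesssim(N-n+1)\,\ell_{n+1}.
$$
Since $n+1\le N-1$ and the ratios $\ell_{k+1}/\ell_k$ are large, we obtain $\log(1/|I_n|)\le\ell_N\le\frac12\log(1/\eps)$. By \eqref{eq:Dbounds}, $\bD_n\le\eps^{2/5}|I_n|\le n^{-2}|I_n|$. Now \eqref{eq:seed} gives \eqref{eq:recursion}, and in particular $|B_n|\ge S/n$. The claim follows.

In terms of times and phases, \eqref{eq:recursion} reads
$$
t_n=t_{n+1}+\frac{\tau(c_n)+O(n^{-2})}{A_n},\qquad\vartheta_n=\vartheta(c_n)\,\vartheta_{n+1}+O(n^{-2}).
$$
We have $\tau(c_n)/A_n\sim4/(\mu n^2)$, which is the condition \eqref{eq:Lorenz}. We define the deterministic times
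$$
T_n=\sum_{k\ge n}\frac{\tau(c_k)}{A_k}-\frac{s_*}{A_n}\sim\frac4{\mu n}.
$$
We sum the recursion and use \eqref{eq:BN1}. For each fixed $n$ we obtain, uniformly on $\mathcal G$,
\begin{equation}\label{eq:sum}
A_n(T_n-t_n)=-s_*+O(n^{-2})+o(1),\qquad\vartheta_n=\Theta_{n,N}\,\vartheta(B^\circ)+O(1/n)+o(1),
\end{equation}
where $\Theta_{n,N}=\prod_{k=n}^{N-2}\vartheta(c_k)$ is deterministic and has modulus one.

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Tightness and part (i).} When \eqref{eq:Xi} holds, the vorticity $\omega_{n_0}^\sharp=\omega-\zeta$ is bounded in $L^1\cap L^4$. Since $|u|\le1$, it has a bounded first moment, and its time derivative is bounded in $W^{-2,4}$. By the Arzel\`a--Ascoli theorem, $K*\omega_{n_0}^\sharp$ ranges in a fixed compact subset of $\mathcal X$. By \eqref{eq:zeta}, $K*\zeta\to0$ in $\mathcal X$ in probability. Hence the laws of $u_j$ are tight.

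For each divergence-free test field with compact support, the weak formulation of the Euler equation with datum $K*\omega^\circ$ is a continuous functional on $\mathcal X$. Its value at $u_j$ tends to zero in probability. Moreover $\|\omega(t)\|_{L^p}\le\|\omega^\circ\|_{L^p}+\|\zeta(t)\|_{L^p}$, and the $L^p$ norm of the curl is lower semicontinuous on $\mathcal X$. This proves (i).

\medskip\noindent
\emph{The observables.} Let $\chi\in C_c^\infty(\{|x|<2\})$ be radial and equal to $1$ for $|x|\le1$. We define
$$
Q_n(u)=\frac1{M(-s_*)A_nr_n^4}\int\chi(x/r_n^{1/2})\,x^2\operatorname{curl}u(T_n,x)\dif x .
$$
An integration by parts shows that $Q_n$ is continuous on $\mathcal X$. We evaluate it on $\mathcal G$, for fixed $n$ and small $\eps$. By \eqref{eq:sum}, the time $T_n$ is covered by (B2) and (B3).

By (B3), the vortices $k<n$ are confined away from the support of the cutoff, and the cluster $n$ is confined to the disc where the cutoff equals $1$. The noise $\zeta$ contributes $o(1)$. Since the cluster has zero mean,
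$$
\int x^2\omega_n^\sharp\dif x=A_nr_n^4\int x^2w_n^\sharp\dif x+2X_nJ_n .
$$
By Lemma \ref{lem:outer}, (B3) and \eqref{eq:dipole}, we have $|X_n|\lesssim r_n^{2/3}$ and $|J_n|\lesssim A_nr_n^{3+2/3}+o(1)$. Hence the last term contributes $O(r_n^{1/3})+o(1)$ to $Q_n$. By (B2) and \eqref{eq:sum}, we conclude that
\begin{equation}\label{eq:final}
Q_n(u)=\Theta_{n,N}\,\vartheta(B^\circ)+O(1/n)+o(1)\qquad\text{on }\mathcal G .
\end{equation}

\medskip\noindent
\emph{Parts (ii) and (iii).} Since $\mathbb P(\mathcal G)\to1$, \eqref{eq:final} and the portmanteau theorem give $||Q_n|-1|\le C/n$ almost surely for every limit law. By Lemma \ref{lem:prob}, they also give
\begin{equation}\label{eq:anti}
\sup_{y\in\C}\ \mathbf P\big(|Q_n-y|<1/n\big)\le\varpi(C/n).
\end{equation}
Let $t>0$. For all large $n$ we have $T_n<t$, so $Q_n$ is a function of $u|_{[0,t]}$. By \eqref{eq:anti}, any atom of the law of $u|_{[0,t]}$ has mass at most $\varpi(C/n)$. Letting $n\to\infty$ proves (ii).

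If the noise is isotropic, the law of $u_j$ is invariant under rotations, because $\omega^\circ$ is radial and \eqref{eq:NS} has a unique solution. Hence $\mathbf P$ is invariant too. In this case $\Theta_{n,N}\vartheta(B^\circ)$ is uniform on the unit circle. Passing to the limit in its joint law with $Q_n(u_j)$, along a subsequence, \eqref{eq:final} gives the coupling in (iii). \qed

\begin{proof}[Proof of Corollary \ref{cor:reynolds}]
We have $|u|\le1$ almost surely, so we may average the weak formulation of the Euler equation. If $R(T_n)\equiv0$, then $Q_n$ is almost surely constant. This contradicts \eqref{eq:anti} for large $n$.
\end{proof}

\appendix

\section{The spectrum of the shielded vortex}\label{app:spectrum}

Here we prove Proposition \ref{prop:vortex}. In this appendix $r=|x|$. Let $H$ be smooth, with $H=0$ on $(-\infty,0]$, $H=1$ on $[1,\infty)$ and $H'>0$ on $(0,1)$. For small $a>0$ we take
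$$
\bw(r)=H\Big(\frac{r-a}a\Big)-\frac32H\Big(\frac{r-1}a\Big)+\frac12H\Big(\frac{r-r_*}a\Big),
$$
where $r_*=\sqrt3+O(a)$ is chosen so that $\bw$ has zero mean. We write $\bar u=\Omega(r)x^\perp$. On the second transition layer $\Omega=\frac12+O(a)$, and on the third one $\Omega=O(a)$.

\medskip\noindent\emph{Reduction to eigenvalues.}
The operator $-\bar u\cdot\nabla$ generates a group of isometries of $L^1\cap L^4$, and $f\mapsto(K*f)\cdot\nabla\bw$ is compact. Hence $e^{sL}$ has essential growth bound zero. Consequently, for each $\beta>0$, the spectrum in $\Re z\ge\beta$ consists of finitely many eigenvalues of finite multiplicity, and the group is $O(e^{\beta s})$ on the complementary spectral subspace \cite[Proposition IV.2.12 and Theorem V.3.1]{EN}.

The operator $L$ commutes with rotations and vanishes on radial functions. By the eigenvalue equation, generalized eigenfunctions with $\Re z>0$ are sums of functions $f=g(r)\bw'(r)r^{-1}e^{ike\theta}$ with $g$ smooth, $e=\pm1$ and $k\ge1$. The two signs are related by conjugation. For $e=1$, the operator $L$ acts as $g\mapsto-ik\mathsf M_kg$, where
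$$
\mathsf M_kg(r)=\Omega(r)g(r)+\frac1{2k}\int_0^\infty\Big(\frac{\min\{r,r'\}}{\max\{r,r'\}}\Big)^kg(r')\,\bw'(r')\dif r' .
$$
An eigenvalue $c$ of $\mathsf M_k$ corresponds to the growth rate $k\Im c$.

\medskip\noindent\emph{Location of the eigenvalues.}
We consider $\mathsf M_k$ on $L^2(|\bw'|\dif r)=\mathcal H_1\oplus\mathcal H_2\oplus\mathcal H_3$, with one summand for each layer. Since $\bw'$ has a constant sign on each layer, the diagonal blocks are self-adjoint. The other blocks have norm $O((2/3)^k/k)$, uniformly in $a$. Hence $k|\Im c|\le1/50$ on the spectrum for $k\ge k_0$, with $k_0$ independent of $a$.

Let $k<k_0$. The blocks that couple $\mathcal H_1$ with the other two summands are $O(a)$. We rescale the second and third layers to $(0,1)$. On $\mathcal H_2\oplus\mathcal H_3$, the operator is then within $O(a)$ of an operator independent of $a$. This limit operator multiplies the functions with zero mean, with respect to $H'$, by $\frac12$ on the second layer and by $0$ on the third. It acts on the constants by the matrix
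$$
\frac1{2k}\begin{pmatrix}k-\frac32&\frac12\,3^{-k/2}\\[2pt]-\frac32\,3^{-k/2}&\frac12\end{pmatrix},
\qquad\text{with eigenvalues}\qquad
\frac{k-1\pm\sqrt{(k-2)^2-3^{1-k}}}{4k}.
$$
These are real unless $k=2$, in which case they are $(1\pm i/\sqrt3)/8$.

The resolvent of the self-adjoint block on $\mathcal H_1$ is bounded by $1/|\Im c|$, uniformly in $a$. By perturbation theory, for small $a$ the spectrum of every $\mathsf M_k$ lies in $\{k|\Im c|\le1/50\}$, except for two algebraically simple eigenvalues of $\mathsf M_2$ close to $(1\pm i/\sqrt3)/8$. Thus $L$ has one simple growing eigenvalue $\lambda\notin\R$ in the mode $e^{-2i\theta}$, and its conjugate in the mode $e^{2i\theta}$. We have $\mu=1/(4\sqrt3)+O(a)>0.14$. The rest of the spectrum has real part at most $1/50<\mu/4$. This proves (ii), once $\phi^*$ is identified.

\medskip\noindent\emph{The couplings.}
Let $\lambda=2ic$, and let $\psi(r)e^{-2i\theta}$ be the stream function of $\phi$. Then
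$$
\psi''+\frac{\psi'}r-\frac{4\psi}{r^2}=\phi_0=\frac{\bw'\psi}{r(\Omega-c)},
$$
where $c\notin\R$. Near $r=0$, the function $\psi$ equals $-\frac14r^2\int\phi_0(r')\,r'^{-1}\dif r'$. For $r\ge2$ it equals $-\frac14r^{-2}\int\phi_0(r')\,r'^3\dif r'$. Neither integral vanishes, since otherwise $\psi\equiv0$ by uniqueness for this linear differential equation. In particular, $\int x^2\phi\neq0$.

A direct computation shows that $\psi(\Omega-c)^{-1}e^{2i\theta}$ is an eigenfunction of $L^*$. It is smooth and bounded with all its derivatives. Since $\lambda$ is algebraically simple, a multiple $\phi^*$ of it satisfies $\langle\phi,\phi^*\rangle=1$. This proves (i), and shows that $\bw'\phi_0^*/r$ is a nonzero multiple of $\phi_0$.

Now let $e=\nabla^\perp\Psi$, and let $\Psi_0(r)e^{-2i\theta}$ be the component of $\Psi$ in the mode $e^{-2i\theta}$. Then
$$
-\langle e\cdot\nabla\bw,\phi^*\rangle=\int\frac{\bw'}r\,\partial_\theta\Psi\,\phi^*\dif x=C_0\int_0^\infty\Psi_0\,\phi_0\,r\dif r,\qquad C_0\neq0 .
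$$
For the two fields in (iii) we have $\Psi_0=-Z(\xi)r^2/(8\pi)$ and $\Psi_0=-mr^{-2}/(8\pi)$, respectively. The two nonvanishing integrals above give $\gamma_1,\gamma_2\neq0$. \qed

\section{The unstable orbit}\label{app:orbit}

Here we prove Proposition \ref{prop:orbit}, following \cite{Grenier}. Let $W_1=2\Re(e^{\lambda s}\phi)$ and, for $j\ge2$,
$$
W_j(s)=-\int_{-\infty}^se^{(s-s')L}\sum_{i=1}^{j-1}(K*W_i)\cdot\nabla W_{j-i}\dif s' .
$$
By Lemma \ref{lem:smooth} and induction, $W_j$ is supported in $\operatorname{supp}\bw$, and it is $O(e^{j\mu s})$ in every $H^k$. Hence $W^{\mathrm{app}}=\bw+\sum_{j\le j_0}W_j$ solves the Euler equation, for $s\le0$, up to an error $O(e^{(j_0+1)\mu s})$ with the same support.

Let $W^{(k)}$ be the Euler solution that equals $W^{\mathrm{app}}$ at $s=-k$, and let $y$ be the norm of $W^{(k)}-W^{\mathrm{app}}$ in $H^4\cap L^1$. For $s$ below a threshold that depends on $j_0$, we have $\|W^{\mathrm{app}}\|_{H^5}\le\|\bw\|_{H^5}+1$. As long as $y\le1$, the standard energy estimate then gives
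$$
y'\le C_1y+C(j_0)\,e^{(j_0+1)\mu s},
$$
with $C_1$ independent of $j_0$. We choose $j_0$ with $j_0\mu>C_1$. Then $y\lesssim e^{(j_0+1)\mu s}$ for all $s$ below a fixed time, uniformly in $k$. Letting $k\to\infty$ along a subsequence, we obtain a solution $W$ with the stated asymptotics. Its radial velocity is $O(e^{\mu s})$, so its support lies in $\cA$ for $s$ sufficiently negative.

Planar Euler flows in $H^4$ with compactly supported vorticity are global, and they conserve the $L^p$ norms of the vorticity. Hence the velocity stays bounded, and the support grows at most linearly. The bound $\|\nabla K*W(s)\|_{L^\infty}\lesssim e^{Cs_+}$ is the classical consequence of the logarithmic estimate for $\nabla K*W$ in terms of $\|W\|_{L^\infty}$ and $\|\nabla W\|_{L^\infty}$; see \cite[Chapters 3 and 4]{MB}. \qed

\end{document}
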